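\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bT}{\mathbb T}
\newcommand{\bB}{\mathbb B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\Merg}{\mathcal M_{\rm erg}}
\newcommand{\loc}{{\rm loc}}

\title[Ergodic measures with a center of any dimension]{The space of ergodic measures of partially hyperbolic diffeomorphisms with a center of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

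\begin{document}

\begin{abstract}
We describe the ergodic measures of open sets of partially hyperbolic diffeomorphisms whose center bundle has arbitrary dimension $c$ and no dominated splitting. Every ergodic measure, with any number of zero Lyapunov exponents, is approximated weak$\ast$ and in entropy by horseshoes of every index compatible with its exponents. The space of ergodic measures is arcwise connected and locally arcwise connected, and its closure is a union of $c+1$ convex sets. Ergodic measures take all intermediate entropies.

These properties hold on a $C^2$-open and $C^1$-dense subset of the diffeomorphisms with robustly minimal strong foliations whose center is undominated and has periodic Jacobians both above and below $1$. The approximation and connectedness results were known in this class for $c=1$.
\end{abstract}

\maketitle

\section{Introduction}

For a hyperbolic basic set, Sigmund \cite{Sig74,Sig77} showed that periodic measures are dense among the invariant ones and that the ergodic measures form an arcwise connected space. Beyond uniform hyperbolicity, Katok \cite{Kat} approximated hyperbolic ergodic measures by horseshoes, and Gorodetski and Pesin \cite{GorPes} connected those of a given index when the saddles of that index are homoclinically related. A transitive system may, however, carry measures of several indices together with nonhyperbolic ones. D\'iaz, Gelfert, Marcarini, and Rams \cite{DGMR} asked how these pieces fit together. In their skew products with interval fibers, the pieces touch each other along measures with zero exponent.

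There is now a general theory for a one-dimensional center. Approximation of nonhyperbolic measures by horseshoes was proved for circle skew products in \cite{DGR}. It was extended, together with connectedness, to diffeomorphisms with minimal strong foliations by Yang and Zhang \cite{YanZha} and by D\'iaz, Gelfert, and Santiago \cite{DGS}. Bonatti and Zhang \cite{BonZha} obtained approximation by periodic orbits, and \cite{DGRZ} describes the entropies of nonhyperbolic measures. In all these works a measure has at most one zero exponent, and a dominated line bundle carries it.

For a general center, the simplex of an isolated transitive set is understood for $C^1$-generic diffeomorphisms, see \cite{ABC} and also \cite{DGWY}. Those results come from closing and connecting lemmas and give no information on an open set of systems. We know of no open set of diffeomorphisms having measures with several zero exponents for which all ergodic measures were known to be approximated by horseshoes, or for which the space of ergodic measures was known to be connected. This paper provides such open sets and shows that they are dense in a natural class.

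Our outline is that of \cite{DGR,YanZha,DGS}. A typical orbit segment of length $n$ is joined to a blender along the strong foliations, at the cost of a small fraction of $n$ extra iterates. Two difficulties appear in higher dimension. First, the center can expand and contract exponentially along the same segment, so it is too expensive to aim at the segment with the accuracy needed to follow it. Second, no dominated splitting is available, so the transitions may send expanding directions to contracting ones.

We address both by transporting \emph{fields of planes} along strong leaves. The transitions are chosen transverse to these fields, which turns the segment into part of a homoclinic orbit of one fixed horseshoe. All constants along this orbit are bounded by a fixed power of the subexponential error in Oseledets' theorem. A short stay near the horseshoe absorbs them. No center manifolds or Pesin charts are used, and no bunching is assumed.

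Section~\ref{s.setting} contains the hypotheses and results. Section~\ref{s.planes} gives the estimates on planes, which are used in Section~\ref{s.horseshoes} to construct horseshoes. Section~\ref{s.space} deals with the topology of the space of measures. In Appendix~\ref{a.model} we prove that the hypotheses hold robustly and densely, and give examples.

\section{Setting and statement of results}\label{s.setting}

Let $M$ be a closed Riemannian manifold. A diffeomorphism $f$ of $M$ is \emph{partially hyperbolic} if there is a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$, with dimensions $s,c,u\ge1$, such that for a suitable metric and at every point
\[
\|Df|E^s\|<\min\{1,m(Df|E^c)\},\qquad \max\{1,\|Df|E^c\|\}<m(Df|E^u).
\]
Here $m(A)=\|A^{-1}\|^{-1}$. We write $W^{ss}_r(x)$ and $W^{uu}_r(x)$ for the balls of radius $r$ in the strong stable and strong unstable leaves of $x$. A foliation is \emph{minimal} if all its leaves are dense.

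Let $\Merg$ be the space of ergodic probability measures of $f$ with the weak$\ast$ topology. Given a dense sequence $(\varphi_i)$ in the unit ball of $C^0(M)$, we metrize this topology by the norm $\|\nu\|^2=\sum_i2^{-i}(\int\varphi_i\,d\nu)^2$. Denote the center Lyapunov exponents of $\mu\in\Merg$ by $\chi_1(\mu)\ge\dots\ge\chi_c(\mu)$, and put $\chi_0=+\infty$ and $\chi_{c+1}=-\infty$. For $0\le j\le c$ let
\[
\cE_j=\{\mu\in\Merg:\chi_j(\mu)\ge0\ge\chi_{j+1}(\mu)\},\qquad \cK_j=\overline{\cE_j},
\]
with the closure taken among invariant measures. A measure with exactly $k$ zero exponents belongs to $k+1$ consecutive sets $\cE_j$.

A \emph{horseshoe} is a hyperbolic set $\Lambda=\bigcup_{0\le i<N}f^i(\Lambda_0)$, where $f^N$ restricted to the compact set $\Lambda_0$ is conjugate to a full shift. We allow the shift on one symbol. Its \emph{center index} is $j$ if its unstable bundle has dimension $u+j$. Local stable and unstable manifolds of its points have a small fixed size.

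Distances between planes are measured in the Grassmann bundle. Given $\theta>0$, a plane in $T_yM$ is \emph{$u$-admissible} if it is $\theta$-close to a plane $P$ with $E^u_y\subset P\subset E^c_y\oplus E^u_y$. Exchanging $E^u$ and $E^s$ defines \emph{$s$-admissible} planes.

A $C^2$ partially hyperbolic diffeomorphism is \emph{$j$-blending} if there are a horseshoe $\Lambda$ of center index $j$ and constants $\theta,r_0,C_0>0$ with the following properties.

\begin{enumerate}
\item[(H1)] Let $x\in M$ and $0<r\le r_0$. Let $P$ be a field of $u$-admissible $(u+j)$-planes on $W^{uu}_r(x)$ with Lipschitz constant at most $1/r$. Then there are $y\in W^{uu}_r(x)$, $z\in\Lambda_0$, and $0\le t\le C_0|\log r|$ such that
\[
f^t(y)\in W^s_\loc(z),\qquad \angle\big(Df^tP(y),\,T_{f^t(y)}W^s_\loc(z)\big)\ge 1/C_0 .
\]
\item[(H2)] The same holds for $f^{-1}$ and the same horseshoe, with $W^{ss}_r(x)$, $s$-admissible $(s+c-j)$-planes, and $W^u_\loc(z)$.
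\end{enumerate}
We say that $f$ is \emph{blending} if it is $j$-blending for every $0\le j\le c$ and, in addition,
\begin{enumerate}
\item[(H3)] all center exponents of some ergodic measure vanish.
\end{enumerate}

\begin{theorem}\label{t.approx}
Let $f$ be $j$-blending, and let $\mu$ be a finite convex combination of measures in $\cE_j$. For every $\varepsilon>0$ there is a horseshoe $\Gamma$ of center index $j$ such that every invariant measure on $\Gamma$ is $\varepsilon$-close to $\mu$ and $|h_{\rm top}(f|\Gamma)-h_\mu(f)|<\varepsilon$.
\end{theorem}

\begin{theorem}\label{t.space}
Let $f$ be blending.
\begin{enumerate}
\item The closure of $\Merg$ is $\cK_0\cup\dots\cup\cK_c$. Each $\cK_j$ is convex, and the hyperbolic periodic measures of center index $j$ are dense in it.
\item The sets $\Merg\cap\cK_j$ are contractible and have a common point.
\item The space $\Merg$ is arcwise connected and locally arcwise connected.
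\item Every number in $[0,h_{\rm top}(f))$ is the entropy of an ergodic measure supported on a horseshoe.
\end{enumerate}
\end{theorem}

The next result shows that the hypotheses are often satisfied.

\begin{theorem}\label{t.dense}
Let $\cU$ be a $C^1$-open set of partially hyperbolic diffeomorphisms whose two strong foliations are minimal. Suppose that $f\in\cU$ has a periodic orbit whose center exponents all vanish. Then every $C^1$-neighborhood of $f$ contains a nonempty $C^2$-open set of blending diffeomorphisms.
\end{theorem}

\begin{corollary}\label{c.dense}
Let $\cU$ be as above. Suppose that for every $f\in\cU$ the bundle $E^c$ has no dominated splitting, and that the sum of the center exponents is positive on some periodic orbit and negative on another. Then the conclusions of Theorems~\ref{t.approx} and~\ref{t.space} hold, for all $j$, on a $C^2$-open and $C^1$-dense subset of $\cU$.

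For every closed connected manifold $N$ of dimension $c\ge1$ there is such a nonempty set $\cU$ on $\bT^2\times N$ with center dimension $c$.
\end{corollary}

\begin{remark}[Discussion of the hypotheses]
For $c=1$, the class in Corollary~\ref{c.dense} is the one of \cite{YanZha}, where the conclusion is $C^1$-open. See \cite{BDU,CroPot} for minimality in that case.

Conditions (H1) and (H2) ask for a blender \cite{BonDia} with several center directions, as in \cite{NasPuj,ACW}, which is visible from every strong leaf and in every admissible direction. Blenders acting on tangent planes appear in \cite{BarRai}. These conditions exclude exposed pieces like those of \cite{DGMR}, whose strong leaves never reach the core. Condition (H3) is used only to join the sets $\cK_j$.
\end{remark}

\begin{remark}[Scope]
Minimality is assumed in Theorem~\ref{t.dense}; we do not derive it from transitivity. We do not treat centers with a dominated splitting, and we obtain openness only in the $C^2$ topology. The question of \cite{ABC} on periodic approximation inside non-isolated homoclinic classes is not addressed.
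\end{remark}

\section{Weakly stable and weakly unstable planes}\label{s.planes}

In this section and the next, $f$ is $C^2$, and $C$ denotes constants that depend only on $f$ and on the data in (H1) and (H2). The parameter $K$ is large compared with these constants. We write $K^{O(1)}$ for a power of $K$ whose exponent depends only on the same data.

Consider an orbit segment $x_0,\dots,x_n$ with $n\le K$, and planes $P_k=Df^kP_0\subset T_{x_k}M$. The family $(P_k)$ is \emph{$K$-unstable} if, for all $0\le k\le l\le n$, both the inverse of $Df^{l-k}\colon P_k\to P_l$ and the induced map
\[
T_{x_k}M/P_k\longrightarrow T_{x_l}M/P_l
\]
have norm at most $K$. It is \emph{$K$-stable} if the reversed family is $K$-unstable for $f^{-1}$. No domination is required. Prolonging the segment by $O(\log K)$ iterates turns a $K$-unstable family into a $K^{O(1)}$-unstable one. The next two lemmas also apply to $f^{-1}$.

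\begin{lemma}\label{l.complement}
Let $(Q_k)$ be $K$-stable, and let $P_0$ be a complement of $Q_0$ with $\angle(P_0,Q_0)\ge1/K$. Then $P_k=Df^kP_0$ is a $K^{O(1)}$-unstable family, and $\angle(P_k,Q_k)\ge K^{-O(1)}$ for $0\le k\le n$.
\end{lemma}

\begin{proof}
With respect to $Q_k\oplus Q_k^\perp$, write
\[
Df(x_k)=\begin{pmatrix}\alpha_k&\beta_k\\0&\gamma_k\end{pmatrix}.
\]
Put $\alpha_{l,k}=\alpha_{l-1}\cdots\alpha_k$ and define $\gamma_{l,k}$ likewise, so that $\|\alpha_{l,k}\|,\|\gamma_{l,k}^{-1}\|\le K$. The plane $P_k$ is the graph of a map $X_k\colon Q_k^\perp\to Q_k$, and $X_{k+1}=(\alpha_kX_k+\beta_k)\gamma_k^{-1}$. Therefore
\begin{equation}\label{e.slope}
X_l=\alpha_{l,0}X_0\gamma_{l,0}^{-1}+\sum_{k<l}\alpha_{l,k+1}\beta_k\gamma_{l,k}^{-1},
\end{equation}
and $\|X_l\|\le K^2(K+Cn)$. This bounds the angles. The natural isomorphisms $P_k\to T_{x_k}M/Q_k$ and $Q_k\to T_{x_k}M/P_k$ commute with $Df$. They and their inverses have norm at most $1+\|X_k\|$. The two bounds for $(Q_k)$ thus give the two bounds for $(P_k)$.
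\end{proof}

\begin{lemma}\label{l.nearby}
Let $(P_k)$ be $K$-unstable along $(x_k)$, and let $\rho\le K^{-10}$. Suppose that $(y'_k)$ is an orbit segment with $d(y'_k,x_k)\le\rho$ for all $k$, and that $P'_0$ is a plane at $y'_0$ with $d(P'_0,P_0)\le\rho$. Then $P'_k=Df^kP'_0$ is a $K^2$-unstable family. For any two such families,
\[
d(P'_n,P''_n)\le K^{10}\Big(d(P'_0,P''_0)+\max_kd(y'_k,y''_k)\Big).
\]
\end{lemma}

\begin{proof}
Use the exponential chart at $x_k$ and the decomposition $P_k\oplus P_k^\perp$. Let $\alpha_k,\gamma_k$ now be the diagonal blocks of $Df(x_k)$ for this decomposition. Write $P'_k$ as the graph of $Y'_k\colon P_k\to P_k^\perp$. Then
\[
Y'_{k+1}=\gamma_kY'_k\alpha_k^{-1}+R_k(Y'_k,y'_k),\qquad R_k(0,x_k)=0 .
\]
Put $\sigma=K^{-5}$. Since $Df$ is Lipschitz, on the region $\|Y\|\le\sigma$, $d(y,x_k)\le\rho$ the map $R_k$ is $C\sigma$-Lipschitz in $Y$ and $C$-Lipschitz in $y$. All compositions of the linear maps $Y\mapsto\gamma_kY\alpha_k^{-1}$ have norm at most $K^2$, and $nK^2C\sigma\le1/2$. As long as two solutions stay in this region, variation of constants gives
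\[
\max_k\|Y'_k-Y''_k\|\le2K^2\|Y'_0-Y''_0\|+2CnK^2\max_kd(y'_k,y''_k).
\]
Comparing with the zero solution, we get $\|Y'_k\|\le K^5\rho\le\sigma$ by induction on $k$. So the estimate holds for all $k\le n$, which proves the stated inequality.

In the coordinates given by $P_k$ and $P_k^\perp$, the maps induced by $Df$ on $P'_k$ and on its quotient are $\alpha_k+O(\sigma)$ and $\gamma_k+O(\sigma)$. The products to be estimated therefore have norm at most $CK(1+CK\sigma)^n\le K^2$.
\end{proof}

\begin{lemma}\label{l.typical}
Let $\mu\in\cE_j$ and $\delta>0$. For $\mu$-almost every $x$ and all large $n$, the segment $x,\dots,f^n(x)$ carries an $e^{\delta n}$-stable family of $(s+c-j)$-planes $Q_k$ with $E^s\subset Q_k\subset E^s\oplus E^c$.
\end{lemma}

\begin{proof}
Let $E^-,E^0,E^+$ be the sums of the Oseledets spaces with negative, zero, and positive exponents. Since $\mu\in\cE_j$, we can choose $Q_0$ of dimension $s+c-j$ with $E^-\subset Q_0\subset E^-\oplus E^0$. It lies between $E^s$ and $E^s\oplus E^c$.

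By the tempered form of Oseledets' theorem, for large $n$ and $0\le k\le l\le n$ the following maps have norm at most $e^{\delta n/2}$: the map $Df^{l-k}$ on $E^-\oplus E^0$ at $f^k(x)$, the map $Df^{k-l}$ on $E^0\oplus E^+$ at $f^l(x)$, and the projection onto $E^0\oplus E^+$ along $E^-$ at $f^l(x)$. The first bound controls $Df^{l-k}|Q_k$. As $E^-\subset Q_l$, the projection does not change the class of a vector modulo $Q_l$. So the other two bounds control the inverse of the quotient map.
\end{proof}

\section{Approximation by horseshoes}\label{s.horseshoes}

Assume that $f$ is $j$-blending. Let $E^u_\Lambda\oplus E^s_\Lambda$ be the hyperbolic splitting of the horseshoe $\Lambda$ in (H1) and (H2).

\begin{proposition}\label{p.homoclinic}
There are $b>0$ and $\lambda\in(0,1)$ such that the following holds for large $K$. Let $x_0,\dots,x_n$, with $n\le K$, carry a $K$-stable family of $(s+c-j)$-planes $Q_k$ lying between $E^s$ and $E^s\oplus E^c$. Then there are an orbit $(w_k)_{k\in\bZ}$, an invariant splitting $U_k\oplus S_k$ along it with $\dim U_k=u+j$, points $z^\pm\in\Lambda_0$, and integers $0\le t^\pm\le b\log K$ such that:
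\begin{enumerate}
\item[(a)] $d(w_k,x_k)\le1/K$ for $0\le k\le n$.
\item[(b)] For $k\ge0$, the triple $(w,U,S)$ at time $n+t^++k$ is $K^b\lambda^k$-close to $(f^k(z^+),E^u_\Lambda,E^s_\Lambda)$. At time $-t^--k$ it is $K^b\lambda^k$-close to $(f^{-k}(z^-),E^u_\Lambda,E^s_\Lambda)$.
\item[(c)] $\angle(U_k,S_k)\ge K^{-b}$ for all $k$. If $k\le l$, and $e$ is the number of integers in $[k,l)\setminus[0,n)$, then
\[
\|Df^{l-k}|S_k\|\le K^b\lambda^e,\qquad\|Df^{k-l}|U_l\|\le K^b\lambda^e .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Entering the segment.} Put $r=K^{-12}$. The forward orbit of any $y\in W^{ss}_r(x_0)$ stays $r$-close to that of $x_0$. Transport $Q_n$ to $f^n(y)$ by the exponential chart at $x_n$, and pull it back by $Df^n$ to a plane $Q(y)$ at $y$. By Lemma~\ref{l.nearby} for $f^{-1}$, the field $Q$ has Lipschitz constant at most $CK^{10}\le1/r$, and the iterates of each $Q(y)$ form a $K^2$-stable family. The plane $Q(y)$ is $CK^{-2}$-close to $Q_0$, and hence $s$-admissible.

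By (H2), there are $y^-\in W^{ss}_r(x_0)$, $z^-\in\Lambda_0$, and $t^-=O(\log K)$ with $f^{-t^-}(y^-)\in W^u_\loc(z^-)$. Moreover, at this point the angle between the unstable manifold and the pullback of $Q(y^-)$ is at least $1/C_0$. After $t^-$ iterates the angle is still at least $K^{-O(1)}$. By Lemma~\ref{l.complement}, the tangent planes to the unstable manifolds along
\[
f^{-t^-}(y^-),\dots,f^n(y^-)
\]
form a $K_1$-unstable family, for some $K_1=K^{O(1)}$ with $K_1\ge K+t^-$.

\emph{Leaving the segment.} Put $r_1=K_1^{-12}$. For $y\in W^{uu}_{r_1}(f^n(y^-))$, the backward orbit of $y$ stays $r_1$-close to that of $f^n(y^-)$, and the distance between them tends to zero exponentially. Thus $f^{-n-t^-}(y)$ lies in a slightly enlarged local unstable manifold of $z^-$. These manifolds are $C^2$ disks with uniformly bounded curvature.

Let $P(y)$ be the tangent plane at $y$ to the image of this disk. It contains $E^u$. It is contained in $E^c\oplus E^u$, because its vectors are contracted in the past. By Lemma~\ref{l.nearby}, the field $P$ has Lipschitz constant at most $CK_1^{10}\le1/r_1$, and the last $n+t^-$ preimages of each $P(y)$ form with it a $K_1^2$-unstable family.

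Apply (H1) to $P$. We obtain $y^+\in W^{uu}_{r_1}(f^n(y^-))$, $z^+\in\Lambda_0$, and $t^+=O(\log K)$. Define
\[
w_k=f^{k-n}(y^+),\qquad U_k=Df^{k-n}P(y^+).
\]
Let $(S_k)$ be the invariant family which is tangent to $W^s_\loc(z^+)$ at time $n+t^+$. Then (a) holds, since $r+r_1\le1/K$.

\emph{The estimates.} On the interval $[-t^-,n+t^+]$, the family $(U_k)$ is $K^{O(1)}$-unstable. At the last time its angle with $S_k$ is at least $1/C_0$. Lemma~\ref{l.complement} for $f^{-1}$ shows that on this interval $(S_k)$ is $K^{O(1)}$-stable and $\angle(U_k,S_k)\ge K^{-O(1)}$.

For $k\ge n+t^+$ the orbit lies on local stable manifolds of $\Lambda$. There $S_k$ is uniformly contracted and $T_{w_k}M/S_k$ is uniformly expanded. By \eqref{e.slope}, the angle remains at least $K^{-O(1)}$, so $U_k$ expands exponentially up to a factor $K^{O(1)}$. The plane $U_k$ enters the unstable cone of $\Lambda$ after $O(\log K)$ iterates. Since $Df$ is Lipschitz and $w_k$ approaches the orbit of $z^+$ exponentially, $U_k$ and $S_k$ then approach $E^u_\Lambda$ and $E^s_\Lambda$ exponentially.

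The same argument for $f^{-1}$ applies for $k\le-t^-$. This gives (b). Multiplying the bounds on the three intervals and using $\lambda^{-t^\pm}=K^{O(1)}$ gives (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.approx}]
Write $\mu=\sum_{i=1}^pa_i\mu_i$ with $a_i>0$ and $\mu_i\in\cE_j$. Fix a small $\delta>0$. For large $n$ put $K=e^{\delta n}$ and $n_i=\lfloor a_in\rfloor$. Constants in $O(\cdot)$ may now depend on $p$, but not on $\delta$ or $n$.

\emph{Choice of segments.} By Katok's entropy formula \cite[Theorem 1.1]{Kat}, there is $\varepsilon_0>0$ such that, for large $n$, every set of $\mu_i$-measure larger than $1/2$ contains an $(n_i,\varepsilon_0)$-separated set with at least $e^{(h_{\mu_i}(f)-\delta)n_i}$ points. By Birkhoff's theorem and Lemma~\ref{l.typical}, we can choose such a set $X_i$ so that each of its segments of length $n_i$ has empirical measure $\delta$-close to $\mu_i$ and satisfies the hypothesis of Proposition~\ref{p.homoclinic}.

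Apply that proposition to every $x\in X_i$. There are only $O(n^2)$ possible pairs $(t^-,t^+)$. After discarding points, we may assume that the pair is constant on each $X_i$ and that
\begin{equation}\label{e.card}
\#X_i=\big\lceil e^{(h_{\mu_i}(f)-2\delta)n_i}\big\rceil .
\end{equation}

\emph{The pseudo-orbits.} Let $f^{N_0}|\Lambda_0$ be the shift in the definition of $\Lambda$. Choose a multiple $m$ of $N_0$ with $m=b'\log K+O(1)$. The large constant $b'$ will be independent of $\delta$ and $n$. The \emph{piece} of $x\in X_i$ is its orbit $(w_k)$ for $-t^--m\le k<n_i+t^++m$.

To join the piece of $x$ to that of $x'$, choose $z\in\Lambda_0$ by concatenating itineraries. Before time $2m$ it has the itinerary of $z^+(x)$. From time $2m$ on it has the itinerary of $f^{-2m}(z^-(x'))$. The \emph{link} is the segment $f^k(z)$, $m\le k<3m$, with the splitting $E^u_\Lambda\oplus E^s_\Lambda$. Points of $\Lambda_0$ whose itineraries agree on $[-m,m]$ are exponentially close in $m$, and the splitting of $\Lambda$ is H\"older. Together with (b), this shows that at both ends of the link the points and the splittings match up to an error
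\[
\eta\le K^{O(1)}\lambda^m,
\]
after increasing $\lambda<1$ if necessary.

Every sequence in $\Sigma=(X_1\times\dots\times X_p)^\bZ$ now defines a pseudo-orbit $(q_k)_{k\in\bZ}$, made of pieces and links, with a splitting $U_k\oplus S_k$. Each symbol occupies the same number $N=n+O(\delta n)$ of iterates. We may assume $N\le K$.

\emph{Shadowing.} Let $F_k=\exp_{q_{k+1}}^{-1}\circ f\circ\exp_{q_k}$, so that $|F_k(0)|\le C\eta$. There are linear isomorphisms $B_k$ that preserve the splitting, equal $DF_k(0)$ except at the jumps, and differ from it by at most $C\eta$ at the jumps. Each correction changes the estimates on $S_k$ and $U_k$ by a factor of at most $2$.

By (c), if $b'$ is large, a complete piece with its link contracts $S$, and in the past contracts $U$, by a factor of at least $2$. An incomplete piece or link costs at most $K^{O(1)}$. Hence, for $k\le l$ and $B_{l,k}=B_{l-1}\cdots B_k$,
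\begin{equation}\label{e.dichotomy}
\|B_{l,k}|S_k\|,\ \|B_{l,k}^{-1}|U_l\|\le K^{O(1)}2^{-(l-k)/N}.
\end{equation}
The projections of the splitting have norm at most $K^{O(1)}$. These exponents do not depend on $b'$. So by increasing $b'$ we can make $\eta$ smaller than any prescribed negative power of $K$.

Summing the geometric series in \eqref{e.dichotomy}, we see that the operator $(v_k)\mapsto(v_{k+1}-B_kv_k)$ on bounded sequences has an inverse of norm at most $G=K^{O(1)}$. The map $v\mapsto F_k(v)-B_kv$ has Lipschitz constant $C(\eta+R)$ on the ball of radius $R$. Take $G^2\eta$ small. By the contraction principle, the equations $v_{k+1}=F_k(v_k)$ have a unique solution in a ball of radius $CG\eta\le1/K$. This solution is an orbit of $f$ shadowing $(q_k)$.

Along this orbit the derivative differs from $B_k$ by $O(G\eta)$. An exponential dichotomy persists, with the same dimensions and comparable constants, under perturbations that are polynomially small in its constant and its rate; see \cite[Chapter 2]{Pal}. With $b'$ large, all the shadowing orbits are therefore hyperbolic, with uniform constants and unstable dimension $u+j$.

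\emph{Conclusion.} Let $\pi\colon\Sigma\to M$ give the initial point of the shadowing orbit. By uniqueness, $\pi$ is continuous and intertwines the shift with $f^N$. It is injective, because each $X_i$ is $\varepsilon_0$-separated, the times $t^\pm$ are constant on $X_i$, and the chosen segments are followed within $2/K$. Thus $\Gamma=\bigcup_{0\le i<N}f^i(\pi(\Sigma))$ is a horseshoe of center index $j$. By \eqref{e.card},
\[
h_{\rm top}(f|\Gamma)=\frac1N\sum_i\log\#X_i=h_\mu(f)+O(\delta).
\]
For large $n$, the empirical measure of the $N$ iterates corresponding to any symbol is $O(\delta)$-close to $\mu$. The same then holds for every invariant measure on $\Gamma$. It remains to take $\delta$ small.
\end{proof}

\section{The space of ergodic measures}\label{s.space}

We pass from convexity to connectedness by a category argument. It is a variant, for convex sets that need not be faces, of the known properties of the Poulsen simplex \cite{LOS}.

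\begin{lemma}\label{l.baire}
Let $\cK$ be a compact convex set of invariant measures in which the ergodic ones are dense. Let $Z$ be a compact metric space, $Z_0\subset Z$ a nonempty closed set, and $g\colon Z\to\cK$ continuous. Then $g$ is a uniform limit of continuous maps $Z\to\cK$ that agree with $g$ on $Z_0$ and take ergodic values on $Z\setminus Z_0$.
\end{lemma}

\begin{proof}
Let $\tau_\nu$ be the ergodic decomposition of $\nu$, and define
\[
e(\nu)=\int\|\mu-\nu\|^2\,d\tau_\nu(\mu)
=\inf_{n\ge1}\sum_i2^{-i}\int\Big(\frac1n\sum_{k<n}\varphi_i\circ f^k-\int\varphi_i\,d\nu\Big)^2d\nu .
\]
The equality follows from the mean ergodic theorem, since conditional expectation on the invariant sets does not increase the $L^2$ norm. So $e$ is upper semicontinuous, and it vanishes exactly on ergodic measures. If $\nu$ is a convex combination of ergodic measures from a set of diameter $D$, then $e(\nu)\le D^2$.

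Consider the complete metric space of continuous maps $h\colon Z\to\cK$ that agree with $g$ on $Z_0$. Put $Z_n=\{z:d(z,Z_0)\ge1/n\}$. The condition that $e\circ h<1/n$ on $Z_n$ is open. We show that it is dense.

Given $h$ and $\sigma>0$, cover $Z$ by finitely many open sets $O_a$ such that $h(O_a)$ lies within $\sigma$ of an ergodic measure $\mu_a\in\cK$. Take a subordinate partition of unity $(\rho_a)$ and put $h'=\sum_a\rho_a\mu_a$. Then $\|h'-h\|\le\sigma$ and $e\circ h'\le4\sigma^2$. Let $\psi\colon Z\to[0,1]$ be continuous, equal to $0$ on $Z_0$ and to $1$ on $Z_n$. For small $\sigma$, the map $\psi h'+(1-\psi)h$ is the required approximation. Baire's theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.space}]
The sets $\cE_j$ cover $\Merg$. Periodic measures on a horseshoe of center index $j$ belong to $\cE_j$, and by Theorem~\ref{t.approx} they approximate every element of the convex hull of $\cE_j$. This proves (1).

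The measure $\mu_0$ given by (H3) belongs to every $\cE_j$. Apply Lemma~\ref{l.baire} with
\[
Z=\cK_j\times[0,1],\qquad Z_0=\cK_j\times\{0,1\},\qquad g(\nu,t)=(1-t)\nu+t\mu_0 .
\]
The resulting map restricts to a contraction of $\Merg\cap\cK_j$ within itself. This proves (2), and shows that $\Merg$ is path connected.

If $\mu\in\Merg$, then every sufficiently close $\nu\in\Merg$ lies in a set $\cK_j$ that also contains $\mu$, because these sets are closed and finite in number. For $\nu\ne\mu$, apply Lemma~\ref{l.baire} to the segment from $\mu$ to $\nu$. It gives a path of ergodic measures joining them within distance $2\|\mu-\nu\|$ of $\mu$. As paths in a metric space contain arcs with the same endpoints, (3) follows.

Finally, let $0\le h<h_{\rm top}(f)$. The variational principle and Theorem~\ref{t.approx} give a horseshoe with entropy larger than $h$. Bernoulli measures on its full shift yield ergodic measures of $f$ with every entropy between zero and that of the horseshoe. This proves (4).
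\end{proof}

\appendix
\section{Blending diffeomorphisms. Proof of Theorem~\ref{t.dense}}\label{a.model}

We use Franks' lemma \cite{Fra} in its standard form. A small change of the derivative along a finite orbit segment is realized by a $C^1$-small perturbation that preserves the segment and is supported arbitrarily close to it. The new map can be taken affine, in charts, near those points. All perturbations below are small enough to stay in $\cU$.

\subsection{An affine model}

For $0\le j\le c$ put $L_j=\operatorname{diag}(2I_j,\frac12I_{c-j})$. Let $\cL$ be a finite $\frac1{100}$-dense subset of
\[
\{L\in{\rm GL}(c,\bR):\det L>0,\ \|L\|\le2,\ \|L^{-1}\|\le2\}
\]
that contains every $L_j$. Let $\cV$ be a finite $\frac1{100}$-dense subset of the ball of radius $3$ in $\bR^c$. Consider the box
\[
\mathbf Q=\bB^s\times[-10,10]^c\times\bB^u,
\]
where $\bB^s$ and $\bB^u$ are closed unit balls, with coordinates $\xi=(\xi_s,\xi_c,\xi_u)$.

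\begin{proposition}\label{p.model}
Let $f$ be as in Theorem~\ref{t.dense}. Arbitrarily $C^1$-close to $f$ there is a smooth diffeomorphism $g$, with a periodic point $p$, an integer $N_0$, and a chart centered at $p$ containing $\mathbf Q$, such that:
\begin{enumerate}
\item The disk $\{0\}\times\{0\}\times\bB^u$ lies in the strong unstable leaf of $p$, and along it $E^c\oplus E^u=\bR^c\times\bR^u$. The symmetric statement holds for $\bB^s$.
\item For each $(L,v)\in\cL\times\cV$ there are $A,B,a,b$, with $\|A\|,\|B^{-1}\|\le10^{-3}$, such that near the slab $\{\xi\in\mathbf Q:B(\xi_u-a)\in\bB^u\}$ the map $g^{N_0}$ is the \emph{branch}
\[
\xi\longmapsto\big(A\xi_s+b,\ L\xi_c+v,\ B(\xi_u-a)\big).
\]
\item The sets $A\bB^s+b$ of the different branches are disjoint and lie in the interior of $\bB^s$. The same holds for the sets $B^{-1}\bB^u+a$ in $\bB^u$.
\end{enumerate}
\end{proposition}

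\begin{proof}
\emph{A neutral periodic point.} A real matrix with all eigenvalues on the unit circle is a limit of matrices of finite order. Indeed, split it into companion blocks and approximate each characteristic polynomial by a real polynomial whose roots are distinct roots of unity. So, after a perturbation, $f$ is smooth and has a periodic point $p$ such that, for a multiple $\tau$ of its period and in a chart at $p$,
\[
f^\tau(\xi)=(A_s\xi_s,\ \xi_c,\ A_u\xi_u).
\]
Here the coordinate spaces are $E^s_p,E^c_p,E^u_p$. We choose norms in which $A_s$ and $A_u^{-1}$ are contractions.

\emph{One homoclinic orbit.} By minimality, the strong unstable leaf of $p$ accumulates on a nonperiodic point of its local strong stable leaf. Hayashi's connecting lemma \cite{Hay,WenXia} provides a perturbation, supported near finitely many iterates of that point, with an orbit going from a point $(0,0,a_0)$ to a point $(b_0,0,0)$. The past of the first point and the future of the second stay in the region where the dynamics is linear. We may smooth the map while keeping these properties.

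Prolong the transition at both ends, so that its length is a multiple of $\tau$ and the invariant splitting at its endpoints is very close to the coordinate splitting. By Franks' lemma we may then assume that it has the local form
\[
(\xi_s,\xi_c,a_0+\xi_u)\longmapsto(b_0+T_s\xi_s,\ T_c\xi_c,\ T_u\xi_u).
\]

\emph{Many homoclinic orbits.} For large $\ell$, consider the orbit of
\[
(0,\ 0,\ a_0+T_u^{-1}A_u^{-\ell}a_0).
\]
It follows the transition, makes $\ell$ linear returns, follows the transition again, and arrives at $(b_0+T_sA_s^\ell b_0,0,0)$. These orbits are distinct. Along each of them the return map is affine and block diagonal, with center block $T_c^2$ of positive determinant.

Assign a different one of these orbits to each pair $(L,v)$. Join $T_c^2$ to $L$ by a path of invertible matrices, and subdivide the path into small steps. Realize the steps by Franks' lemma at successive points of the forward tail of the assigned orbit. The supports can be taken pairwise disjoint and away from the other points of the chosen orbits and from the orbit of $p$. The center block of the prolonged transition is now $L$. At one further point of the tail, add the center translation $\rho v$, using a fixed bump function. For small $\rho>0$ this perturbation is $C^1$-small. Call the resulting map $g$.

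Choose $r_1$ so that the $r_1$-balls in the $s$ and $u$ directions, and a neighborhood of their product, lie in the region where $g^\tau$ is still linear. Take $\rho$ much smaller than $r_1$ and than the domains on which the transitions are affine. Rescale the $s$ and $u$ coordinates by $r_1$ and the center coordinate by $\rho$. This gives (1).

Add many linear returns before and after each transition, with bounded adjustments that make all total lengths equal to one number $N_0$. These returns do not change the center coordinate. They make $A$ and $B^{-1}$ as small as desired, and make each slab so thin that it follows its assigned orbit. This gives (2). Since the assigned orbits are distinct, (3) also holds when enough returns are added.
\end{proof}

\subsection{Flat disks and their successors}

Fix $g$ as above, and let $h$ be $C^2$-close to $g$. The branches of $h^{N_0}$ are $C^2$-close to the affine ones.

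For each $j$, the branches $(L_j,v)$, $v\in\cV$, stretch across $\mathbf Q$ in the $u$ directions and the first $j$ center directions. They map into its interior in the remaining directions. By the usual cone and crossing conditions, the points whose entire orbit follows these branches in $\mathbf Q$ form a set $\Lambda^j_0$ on which $h^{N_0}$ is conjugate to a full shift. Its iterates form a horseshoe $\Lambda^j$ of center index $j$. A point whose forward orbit follows these branches in $\mathbf Q$ lies on the stable manifold of a point of $\Lambda_0^j$, and converges to its orbit at a uniform rate.

Let $\cP$ be the set of planes $P$ with $\bR^u\subset P\subset\bR^c\times\bR^u$. The derivative of each affine branch preserves $\cP$ and contracts normally to it. At points of $\cP$, the derivative of its action on planes has norm at most $4$. Choose $\kappa\le10^{-3}$ so small that, for all $h$ close to $g$, every branch preserves the $\kappa$-neighborhood of $\cP$ and is locally $5$-Lipschitz on it.

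A \emph{flat disk} is a graph over $\bB^u$ in $\mathbf Q$ whose tangent planes are $\kappa$-close to $\bR^u$ and whose center coordinate $\xi_c$ over $0$ satisfies $|\xi_c|\le1$. Given a flat disk and $L\in\cL$, choose $v\in\cV$ within $\frac1{100}$ of $-L\xi_c$. The image of the disk under the branch $(L,v)$ contains a flat disk, which we call its \emph{$L$-successor}.

We parametrize flat disks by $\bB^u$. The inverse branch, from a successor back to the original disk, is then $\frac1{500}$-Lipschitz. Suppose that a field of planes on the original disk has values $\kappa$-close to $\cP$ and Lipschitz constant $\ell$. By the chain rule, its image on the successor has Lipschitz constant at most
\begin{equation}\label{e.lip}
\ell/2+\sigma .
\end{equation}
The term $\sigma$ comes from the second derivative of the branch. It is as small as we wish when $h$ is $C^2$-close to $g$, and we take $\sigma\le10^{-3}$.

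\subsection{Verification of the hypotheses}

\emph{Condition (H1).} By Proposition~\ref{p.model}(1) and continuity of the strong foliations, there is a neighborhood $V$ of $p$ with the following property for all $h$ near $g$. The strong unstable leaf through each point of $V$ contains, at bounded distance from that point, a flat disk along which $E^u$ and $E^c\oplus E^u$ are $\kappa/10$-close to the coordinate spaces. By minimality for $g$, compactness, and continuity, there is $R$ such that every strong unstable ball of radius $R$ of every such $h$ meets $V$.

Fix $\theta$ small. By domination, the forward iterates of $u$-admissible planes uniformly approach planes lying between $E^u$ and $E^c\oplus E^u$. Let $P$ be a field as in (H1), with $r$ small. After a number of iterates comparable to $|\log r|$, the image of $W^{uu}_r(x)$ contains one of the flat disks just described. The image field on it is $\kappa$-close to $\cP$, and its Lipschitz constant is at most $r^{-O(1)}$.

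Take $O(|\log r|)$ arbitrary successors. By \eqref{e.lip}, the Lipschitz constant falls below $3\sigma$. The field is now $(\kappa+6\sigma)$-close to a constant plane $P^c\times\bR^u$, where $P^c\subset\bR^c$ has dimension $j$. Choose $L\in\cL$ within $\frac1{100}$ of a rotation that sends $P^c$ to $\bR^j\times\{0\}$. On the $L$-successor, the field lies in the unstable cone of $\Lambda^j$.

From then on, take $L_j$-successors forever. Their preimages are nested compact disks, and a point in their intersection follows the branches defining $\Lambda^j$. After a bounded number of further returns it lies in $W^s_\loc(z)$ for some $z\in\Lambda_0^j$. Its plane is in the unstable cone, while $W^s_\loc(z)$ is tangent to the stable cone. The total time is $O(|\log r|)$, and all constants are independent of $x$, $r$, and $P$. This proves (H1).

\emph{Condition (H2).} The argument is the same for $h^{-1}$, using graphs over $\bB^s$. The inverse branches act on the center by $\xi_c\mapsto L^{-1}(\xi_c-v)$, so we choose $v$ within $\frac1{100}$ of $\xi_c$. The rotation is chosen so that its inverse sends the given $(c-j)$-plane to $\{0\}\times\bR^{c-j}$.

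\emph{Condition (H3).} Robust constructions of this kind appear in \cite{BBD,FNR}; we give the short argument needed here. On a flat disk, take the constant flag $V_1=\bR^u\subset V_2=\bR^c\times\bR^u$, and push it along successors. Both fields remain $\kappa$-close to $\cP$, with Lipschitz constants at most $2\sigma$.

Identify $V_2/V_1$ with $\bR^c$ through the quotient of the tangent space by $V_1+\bR^s$. An affine branch $(L,v)$ acts on this quotient exactly by $L$. So, for $h$ close enough to $g$, its branch acts by a matrix function that is $\frac1{100}$-close to $L$ and $1$-Lipschitz along the disk.

Let $\Phi$ be the product of these matrices along the successors taken so far, viewed as a function on the current disk. We claim that the successors can be chosen so that
\[
\|\Phi-I\|\le\tfrac1{10},\qquad\operatorname{Lip}\Phi\le\tfrac1{100}.
\]
Initially $\Phi=I$. If the bounds hold, choose $L\in\cL$ within $\frac1{100}$ of $\Phi(0)^{-1}$. On the $L$-successor, the new product is within $\frac{1.1+2+1.1}{100}$ of $I$. Its Lipschitz constant is at most $\frac1{500}(\frac3{100}+1.1)$. This proves the claim.

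The nested preimages give a forward orbit along which the cocycle on $V_2/V_1$ and its inverse are bounded. Along it $V_1$ is uniformly expanded and $TM/V_2$ is uniformly contracted. These properties pass to its $\omega$-limit set under $h^{N_0}$ in the flag bundle. Take an ergodic measure on that set, project it to $M$, and average it under $h$. The result is ergodic and has $u$ positive, $s$ negative, and $c$ zero exponents. This proves (H3), and with it Theorem~\ref{t.dense}.\qed

\subsection{Density and examples. Proof of Corollary~\ref{c.dense}}

We use two results of \cite{ABC} for a $C^1$-generic $f$. On a nontrivial isolated transitive set, ergodic measures of full support are dense among the invariant measures \cite[Theorem 3.5]{ABC}. For an ergodic measure $\mu$, there are periodic orbits whose exponents in each bundle of the finest dominated splitting over $\operatorname{supp}\mu$ converge to the mean exponent of $\mu$ in that bundle \cite[Corollary 3.9]{ABC}.

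Let $f\in\cU$ be generic. It is transitive, since its strong foliations are minimal. The integral of $\log|\det Df|E^c|$ takes both signs on invariant measures, so it vanishes on one of them. Hence it is arbitrarily small on ergodic measures of full support. As $E^c$ is a bundle of the finest dominated splitting, $f$ has periodic orbits whose center exponents are all arbitrarily small.

Along such an orbit choose an invariant flag in $E^c$ such that each successive quotient has a single exponent $\chi$. At every point, multiply the corresponding orthogonal summand by $e^{-\chi}$. By Franks' lemma, a small perturbation makes all center exponents of the orbit zero. Thus the maps to which Theorem~\ref{t.dense} applies are dense in $\cU$, which proves the first assertion.

For the examples we use a criterion of Pujals and Sambarino \cite{PujSam}. Suppose that every strong unstable ball of a fixed radius contains a point along whose forward orbit $E^c$ is uniformly expanded. If the strong stable foliation is minimal, then it is minimal for all $C^1$-close diffeomorphisms.

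By compactness, there are a small $\rho>0$ and finitely many smooth diffeomorphisms $g_i$ of $N$, isotopic to the identity, such that for all $y,y'\in N$:
\begin{enumerate}
\item[(i)] some $g_i$, and some $g_i^{-1}$, expands $B(y,\rho)$ by a factor of at least $2$;
\item[(ii)] some $g_i$, and some $g_i^{-1}$, maps $y$ into $B(y',\rho/10)$.
\end{enumerate}
Choose a smooth map $G\colon\bT^2\to\operatorname{Diff}^\infty(N)$ that equals $g_i$ on an open disk $R_i$. For a hyperbolic automorphism $A$ of $\bT^2$ and large $m$, put
\[
F(x,y)=\big(A^{2m}x,\ G(A^mx)(y)\big).
\]
This map is partially hyperbolic, with center tangent to the fibers. Its strong leaves are graphs over the stable and unstable lines of $A$, with slopes tending to zero as $m\to\infty$.

Fix $\ell$ such that every stable segment of length $\ell$ in $\bT^2$ meets every unstable segment of that length. Call a piece of strong leaf over such a segment a \emph{plaque}. For large $m$, the fiber coordinate varies along a plaque by an amount negligible compared with $\rho$. Moreover, for every $i$, each unstable plaque has a part on which $G(A^mx)=g_i$ and whose image is again a plaque. The same holds for stable plaques and $F^{-1}$.

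Starting from any unstable plaque, use (i) to choose successive plaques with expanding fiber maps. Their nested preimages determine a point $q$ whose center is expanded by at least $2$ at each iterate. This is the first condition of the criterion.

Let $I_k$ be the base of the $k$-th plaque and $y_k$ the fiber coordinate of one of its points. The sets $F^{-k}(I_k\times B(y_k,\rho/2))$ shrink to $q$. By (ii), every strong stable leaf contains a plaque whose fiber coordinates lie in $B(y_k,\rho/2)$, and this plaque meets $I_k\times B(y_k,\rho/2)$. It follows that every strong stable leaf accumulates on $q$. Since some iterate of any open set contains an unstable plaque, the strong stable foliation is minimal. By the criterion it is robustly minimal. The same argument for $F^{-1}$ treats the strong unstable foliation.

Finally, we can prescribe $G$ at finitely many periodic points of $A$ outside the disks $R_i$, and take $m$ to be a multiple of their periods. In this way we give $F$ a fixed point with contracting center and one with expanding center. For each $1\le i<c$, we also give it a hyperbolic fixed point whose $i$-th and $(i+1)$-st center eigenvalues, ordered by modulus, form a nonreal conjugate pair. These properties persist under perturbation and exclude a dominated splitting of $E^c$. A small $C^1$-neighborhood of $F$ is the required set $\cU$.\qed

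\end{document}
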